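\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}

\title{Constant-Factor Asymmetric TSP in Almost-Linear Time and in RNC\\ via Reduction to Min-Cost Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We approximate the asymmetric traveling salesman problem on a digraph with $m$ arcs within an absolute constant factor, using minimum-cost flow computations of total size $\tO(m)$ and $\tO(m)$ further time. This gives a randomized $m^{1+o(1)}$-time constant-factor approximation. The algorithm has only polylogarithmically many stages, and it also places constant-factor approximation of asymmetric TSP in RNC.
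\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Maximum flow and minimum-cost flow are now solvable in almost-linear time \cite{CKL22,BCK23}, so a reduction to a few flow computations is a natural goal for any connectivity problem. Two recent papers reach this goal for problems with exponentially many cut constraints. Fleischmann, Li, Saranurak, and Wang \cite{FLSW26} treat directed global minimum cut, and Chandrasekaran and Sagar \cite{CS26} treat the canonical cut hierarchy. Both keep a reference tree, use a flow to enforce only the constraints that the tree respects, and average the flow with the tree. The remaining constraints survive because the tree has slack on them, and the excess of the tree over the optimum shrinks geometrically.

We bring this approach to the linear relaxation of the \emph{asymmetric traveling salesman problem} (ATSP). Let $G=(V,E)$ be a strongly connected digraph with $n\ge2$ vertices, $m$ arcs, and nonnegative costs $c$. A \emph{tour} is a cyclic order $v_1,\ldots,v_n$ of $V$. Its \emph{length} is $\sum_i\dist(v_i,v_{i+1})$, where $\dist$ is the shortest-path distance in $G$. The minimum length is denoted $\OPT$. The standard lower bound on it is the Held--Karp relaxation
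\begin{equation}\label{eq:lp}
\LP:=\min\bigl\{c\cdot x:\ x\ge0\text{ is a circulation},\ x(\delta^-(S))\ge1\text{ for all }\emptyset\ne S\subsetneq V\bigr\},
\end{equation}
where $\delta^-(S)$ is the set of arcs entering $S$. We call a circulation \emph{feasible} if it satisfies these constraints.

For symmetric costs, doubling a minimum spanning tree gives a constant-factor approximation in near-linear time, and also in polylogarithmic parallel time. For asymmetric costs, a constant factor was first achieved by Svensson, Tarnawski, and V\'egh \cite{STV20}. Their algorithm and its refinements solve \eqref{eq:lp} exactly and then run a long sequential merging process with restarts. Can a constant factor be achieved in almost-linear time? Can it be achieved in polylogarithmic depth? We show that the answer to both questions is yes.

\subsection{Previous Work}

\paragraph{Approximation ratio.}
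Frieze, Galbiati, and Maffioli \cite{FGM82} obtained ratio $\log_2n$ by repeated cycle covers. Asadpour et al.\ \cite{AGMOS17} obtained $O(\log n/\log\log n)$ through thin trees. Svensson \cite{Sve15} gave a constant factor for node-weighted instances, and \cite{STV20} extended it to all instances, with ratio $506$. Traub and Vygen lowered the ratio to $22+\varepsilon$ \cite{TV22} and then to $17+\varepsilon$ \cite{TV25}. Vygen \cite{Vyg26} brought it below $15$; see Hajiaghayi and Yun \cite{HY26} for a later improvement. The polynomial-time construction of strong thin trees in \cite{OAI26} is another route to a constant factor. These works aim at the ratio, and their running times are large polynomials.

\paragraph{Fast and parallel algorithms.}
For symmetric costs, Chekuri and Quanrud approximate the Held--Karp bound within $1+\varepsilon$ in $\tO(m/\varepsilon^2)$ time \cite{CQ17a} and use it to speed up Christofides' algorithm \cite{CQ18}. Koh, Weinstein, and Yingchareonthawornchai \cite{KWY25} approximate the same bound in polylogarithmic depth. These algorithms use the fact that the symmetric relaxation is a pure covering program, which \eqref{eq:lp} is not. For ATSP, the algorithm of \cite{FGM82} consists of $O(\log n)$ assignment problems, so it runs in RNC, with a logarithmic ratio. We know of no published constant-factor algorithm for ATSP with subquadratic running time or with polylogarithmic depth.

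\subsection{Our Results}

Except in Corollary~\ref{cor:real}, we assume that $G$ has no loops or parallel arcs and that the costs are integers in $[1,C]$ with $C=n^{O(1)}$. The notation $\tO$ hides powers of $\log n$. An algorithm runs in \emph{flow time} $\tO(s)$ if it uses minimum-cost flow computations on networks of total size $\tO(s)$, with integer data bounded by $n^{O(1)}$, together with $\tO(s)$ further time.

\begin{theorem}\label{thm:main}
There are an absolute constant $\alpha$ and a randomized algorithm that, with high probability, returns a tour of length at most $\alpha\cdot\LP$. The algorithm has the following implementations.
\begin{enumerate}
\item It runs in flow time $\tO(m)$, and hence in time $m^{1+o(1)}$.
\item It runs in polylogarithmic depth with polynomial work, that is, in RNC.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:real}
For arbitrary nonnegative costs, a tour of length at most $2\alpha\cdot\OPT$ can be found with high probability in time $m^{1+o(1)}$, and in RNC.
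\end{corollary}

Our constant is far larger than the best polynomial-time ratios, and we have not tried to optimize it. The parallel implementation has polynomial work; we do not obtain both bounds at once.

Theorem~\ref{thm:main} has two ingredients. Fix a vertex $v_0$. For $\pi\in\mathbb R^V$ and an arc $e=(u,v)$, let $c^\pi_e:=c_e+\pi_u-\pi_v$. We call $\pi$ a \emph{potential} if $c^\pi\ge0$. Let $\val(\pi)$ be the minimum $c^\pi$-cost of a spanning arborescence directed away from $v_0$. It is a lower bound on $\LP$ (see Section~\ref{sec:prelim}). The first ingredient supplies a nearly optimal pair $(x,\pi)$.

\begin{theorem}\label{thm:lp}
For $\varepsilon=1/\log^{O(1)}n$, one can find in flow time $\tO(m)$, with high probability, a feasible circulation $x$ and a potential $\pi$ with $c\cdot x\le(1+\varepsilon)\val(\pi)$.
\end{theorem}

The second ingredient is our main contribution. It rounds such a pair.

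\begin{theorem}\label{thm:round}
There is an integer $k=\Theta(\log n)$ with the following property. Given a feasible circulation $x$ and a potential $\pi$ with $c\cdot x\le(1+k^{-2})\val(\pi)$, one can find in flow time $\tO(m)$, with high probability, a tour of length $O(c\cdot x)$.
\end{theorem}

In both theorems, the entries of $x$ and $\pi$ are polynomially bounded and have a polynomially bounded common denominator.

\subsection{Technical Overview and AI Disclosure}

\paragraph{Solving the relaxation by averaging.}
Our reference object is a feasible circulation $x$. The sets with $x(\delta^-(S))<5/4$ are respected by a few spanning trees, which describe them compactly. We use flows to find a cheap circulation $x'$ that satisfies the constraints for these sets only. Then $(4x+x')/5$ is feasible, because $x$ has enough slack on every other set. The excess cost of the reference shrinks by the factor $4/5$ in each step.

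\paragraph{Rounding in one step.}
Suppose first that the cost of a walk is the total weight of the vertices it visits. Delete disjoint paths of weight at least $D$ until every strongly connected component has radius $O(D)$. Then halve $D$ and repeat inside each component. A deleted path can pay for joining itself to the center of the component it came from. It remains to connect the centers.

A closed walk that meets a component and also leaves it must hit a path that was deleted earlier. So it suffices to put each center on such a walk. We divert one unit of the flow that enters each component through its center, which the deleted paths can also pay for. A single rounding of the resulting circulation then serves all components at all scales. The paths for one scale are found with one depth-first search and $O(\log n)$ rounds of maximum flow.

\paragraph{Paying only for the excess.}
For general costs, the dual of the arborescence problem gives a laminar family of sets, and a walk pays for each set that it enters. A standard reduction leaves sets that each contain an already connected \emph{root}. Entering one of these sets may be expensive, so the deleted paths must avoid doing so. In \cite{STV20,TV22}, exact complementary slackness forces all flow that enters a set to continue to a root. Our $x$ is only nearly optimal, and this can fail.

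We proceed in three steps. We first connect everything except some components that receive mostly flow entering the sets. We then reach these components by a flow whose failures are charged to the excess $x(\delta^-(L))-1$ of the sets $L$, and not to the unavoidable unit of flow. What is still unconnected has so little crossing cost that the first step, repeated, finishes the job.

\paragraph{Comparison to known techniques.}
The averaging step is the marginal contraction of \cite{FLSW26} and the excess halving of \cite{CS26}, with a fractional reference in place of a tree. Like \cite{CS26}, Lemma~\ref{lem:reach} measures only the excess over the forced crossings. The respecting trees are Karger's \cite{Kar00}, used for covering as in \cite{CQ17a}. The exponential weights with monotone increments follow Young \cite{You01}.

In the rounding, backbones, the contraction of missed sets, and the two-layer flow come from \cite{STV20,TV22}. Forcing a crossing with an auxiliary node comes from \cite{Sve15}. Sampling followed by Hoffman's theorem comes from \cite{GHJS09,AGMOS17}. The additions here are the path deletion scheme, which replaces Svensson's merging algorithm, and the treatment of inexact solutions.

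\paragraph{AI disclosure.}
This manuscript, including its proofs, was produced by an AI system and has not been refereed.

\subsection{Preliminaries}\label{sec:prelim}

We write $\delta^+(S)$ for the arcs leaving $S$, and $x(F):=\sum_{e\in F}x_e$. A circulation $x$ satisfies $x(\delta^-(S))=x(\delta^+(S))$ and $c^\pi\cdot x=c\cdot x$. ``With high probability'' means with probability $1-n^{-a}$ for a prescribed constant $a$. We use the following known facts.

\paragraph{Flows.}
For a network of size $s$ with integer bounds and costs at most $n^{O(1)}$, an integral minimum-cost circulation can be found in time $s^{1+o(1)}\log^{O(1)}n$ \cite{CKL22,BCK23}. One shortest-path computation in the residual network \cite{BNW22} then gives $\pi$ under which every unsaturated arc has nonnegative reduced cost. To \emph{round} a circulation $f$ means to find an integral circulation between $\lfloor f\rfloor$ and $\lceil f\rceil$ of no greater cost. This takes one flow computation. By Hoffman's theorem, a circulation between bounds $l\le u$ exists if $l(\delta^+(S))\le u(\delta^-(S))$ for all $S$. All rational data below have polynomially bounded common denominators, and we scale them to integers without comment.

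\paragraph{Cuts.}
An undirected graph has $n^{O(t)}$ cuts whose value is at most $t$ times the minimum \cite{KS96}. So a feasible circulation has $n^{O(t)}$ sets with $x(\delta^-(S))\le t$.

\paragraph{Arborescences.}
By \cite{Edm67,Ful74}, $\val(\pi)$ is the maximum of $\sum_Sz_S$ over weights $z\ge0$ on nonempty sets $S\subseteq V\setminus\{v_0\}$ such that $\sum_{S:e\in\delta^-(S)}z_S\le c^\pi_e$ for all $e$. It can be computed in $\tO(m)$ time \cite{Tar77}. For feasible $x$ we get $c\cdot x\ge\sum_Sz_Sx(\delta^-(S))\ge\val(\pi)$. Adding up a closed walk through $v_0$ and $v$ for every $v$ gives a feasible circulation of cost at most $2n^2C$. Thus $\val(\pi)\le\LP\le2n^2C$. Also $\LP\ge n$ and $\val(0)\ge1$.

\paragraph{Links.}
A \emph{link} is an ordered pair of vertices with a \emph{price} that is at least their distance. A multiset of links is \emph{balanced} if every vertex has equal in-degree and out-degree. Its \emph{components} are those of the underlying undirected graph, with isolated vertices included.

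\section{A near-optimal circulation from respecting trees}\label{sec:lp}

This section proves Theorem~\ref{thm:lp}. Let $\theta\le1/20$ be such that $1/\theta$ is an integer bounded by $\log^{O(1)}n$. The main step is the following contraction.

\begin{lemma}\label{lem:contract}
Given a feasible circulation $x$, one can find in flow time $\tO(m)$, with high probability, a feasible circulation $x^+$ and a potential $\pi$ such that
\[
c\cdot x^+\le\tfrac45\,c\cdot x+\tfrac15(1+O(\theta))\val(\pi).
\]
Here $x^+=(4x+x')/5$, where the denominator of $x'$ is polynomially bounded and does not depend on $x$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Start with the feasible circulation of cost at most $2n^2C$, and apply the lemma $\lceil\log_{5/4}(2n^2C/\theta)\rceil$ times. Let $\pi$ be the best among the returned potentials and $0$. The final circulation costs at most $\theta+(1+O(\theta))\val(\pi)$, and $\val(\pi)\ge1$. Take $\theta$ to be a small multiple of $\varepsilon$. Since there are $O(\log n)$ steps, the denominators stay polynomially bounded.
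\end{proof}

\subsection{The respected sets}

Let $\cC$ be a family of nonempty subsets of $V\setminus\{v_0\}$, with repetitions allowed. For a vector $x'\ge0$, define
\begin{equation}\label{eq:weights}
q_S:=e^{-x'(\delta^-(S))},\qquad \Phi:=\sum_{S\in\cC}q_S,\qquad \ell_e:=\sum_{S\in\cC:\ e\in\delta^-(S)}q_S .
\end{equation}

\begin{lemma}\label{lem:family}
Given a feasible circulation $x$, one can construct in $\tO(m)$ time an implicit nonempty family $\cC$ of polynomial size with the following properties.
\begin{enumerate}
\item With high probability, $\cC$ contains every nonempty $S\subseteq V\setminus\{v_0\}$ with $x(\delta^-(S))<5/4$.
\item For every polynomially bounded $x'\ge0$ and every $\zeta=n^{-O(1)}$, the number $\Phi$ and all numbers $\ell_e$ can be computed to additive error $\zeta\Phi$ in $\tO(m)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
View $x$ as undirected capacities. The minimum cut $\lambda$ is at least $2$, so the sets in part~1 define cuts of value less than $5\lambda/4$. A fractional spanning tree packing of value at least $15\lambda/32$ can be computed and sampled from in $\tO(m)$ time \cite{Kar00,CQ17b,CQ17a}. A sampled tree crosses such a cut at least once, and at most $8/3$ times in expectation. So it crosses at most twice with probability at least $1/6$. We sample $O(\log n)$ trees. With high probability, each of the polynomially many cuts is crossed at most twice by one of them.

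Root each tree $T$ at $v_0$. Let $T_f$ be the set of descendants of $f$ for $f\ne v_0$, and let $T_{v_0}:=\emptyset$. The family $\cC$ consists of the sets $T_f\triangle T_g$, over all sampled trees and all ordered pairs $f\ne g$. This proves part~1.

For part~2, we treat each tree separately. Number its vertices in heavy-light order \cite{ST83}. Then $A_v:=\{f:v\in T_f\}$ is a union of $O(\log n)$ intervals. We have $v\in T_f\triangle T_g$ if and only if exactly one of $f,g$ lies in $A_v$. So, for an arc $e$, the cells $(f,g)$ of the $n\times n$ grid with $e\in\delta^-(T_f\triangle T_g)$ form $O(\log^2n)$ disjoint rectangles. Give each of these rectangles the factor $e^{-x'_e}$. The product of the factors covering a cell is its weight $q_S$. We suppress each diagonal cell with a unit rectangle of factor $\zeta n^{-3}e^{-x'(E)}$, which is negligible because $\Phi\ge e^{-x'(E)}$. It remains to sum the cell weights over each rectangle and over the whole grid.

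Sweep over the rows. For each column, keep its weight in the current row and the sum of its weights in the rows already passed. Opening or closing a rectangle multiplies the first number on a range of columns. Passing a row adds the first number to the second. Both operations apply a nonnegative $2\times2$ matrix to a range, so a segment tree with lazy matrices supports them, along with range sums, in $O(\log n)$ time each. The sum over a rectangle is the difference of two range sums.

Every stored number arises from nonnegative numbers by additions and multiplications, and each rounding error enters each product at most once. Floating-point numbers with $O(\log n)$ bits therefore give any inverse-polynomial relative error. Each range sum is $O(\Phi)$, so the differences have the required additive error.
\end{proof}

\subsection{Covering the respected sets by a circulation}

\begin{lemma}\label{lem:cover}
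For the family $\cC$ of Lemma~\ref{lem:family}, one can find in flow time $\tO(m)$ a circulation $x'$ and a potential $\pi$ such that $x'(\delta^-(S))\ge1$ for all $S\in\cC$ and $c\cdot x'\le(1+O(\theta))\val(\pi)$.
\end{lemma}

\begin{proof}
We begin with the algorithm. Let $M=n^{O(1)}$ be a fixed upper bound on $|\cC|$, and set
\[
U:=\bigl\lceil\theta^{-1}\ln(8n^2CM/\theta)\bigr\rceil,\qquad \sigma:=\theta/(4U).
\]
We keep a circulation $x'$, initially zero, and the largest value $\lambda$ of a potential seen so far, initially $\val(0)$. The quantities \eqref{eq:weights} refer to the current $x'$, and $\widehat\Phi$ denotes an estimate in $[\Phi,(1+\theta)\Phi]$.

The algorithm works in phases of $T$ rounds, where $T$ is fixed below. At the start of a phase, set $\rho:=(1+5\theta)\lambda/\widehat\Phi$. A round consists of the following steps.
\begin{enumerate}
\item If $\widehat\Phi\le e^{-U}$, stop and return $x'/U$ and the best potential.
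\item For each arc, choose a multiple $p_e$ of $\theta/2$ in $[\rho\ell_e,\rho\ell_e+\theta]$, and let $\kappa_e:=(\sigma/m)\lceil mx'_e+1\rceil$.
\item Give each arc a \emph{discounted} copy of cost $c_e-p_e$ and capacity $\kappa_e$, and a second copy of cost $c_e$ and unbounded capacity. Find a minimum-cost circulation, along with its dual $\pi$. Let $\Delta_e$ be the total flow on the two copies of $e$, and add $\Delta$ to $x'$.
\end{enumerate}
At the end of a phase, average its $T$ duals and update $\lambda$. Step~2 is possible by Lemma~\ref{lem:family}, because $\rho\Phi\le2\lambda\le4n^2C$. Any capacity above $\sum_ep_e\kappa_e$ acts as unbounded. On termination, $q_S\le e^{-U}$ for all $S\in\cC$, so $x'/U$ satisfies the constraints.

Next we bound the cost. Consider a round, let $\Delta'$ be the flow on the discounted copies, and put $t_S:=\Delta'(\delta^-(S))$. The optimum of Step~3 is at most zero, so
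\[
c\cdot\Delta\le\sum_ep_e\Delta'_e\le\rho\sum_{S\in\cC}q_St_S+\theta\Delta'(E).
\]
Until the algorithm stops, $\Phi>e^{-U}/2$, and therefore $\rho\le8n^2Ce^U$. The sets with $x'(\delta^-(S))>2U$ thus contribute at most $8n^2CMe^{-U}\Delta'(E)\le\theta\Delta'(E)$ to the right-hand side. For every other set, $t_S\le\sigma(2U+2)\le\theta$, so $t_S\le(1+\theta)(1-e^{-t_S})$. Since $\Delta'(E)\le c\cdot\Delta$, we obtain
\[
(1-2\theta)\,c\cdot\Delta\le(1+\theta)\,\rho\,(\Phi_{\rm before}-\Phi_{\rm after}).
\]
A phase therefore costs at most $(1+O(\theta))\lambda(1-\Phi_{\rm end}/\Phi_{\rm start})$. Bound the last factor by $1$ in the final phase that changes $x'$, and by $\ln(\Phi_{\rm start}/\Phi_{\rm end})$ in the earlier ones. At all times,
\[
c\cdot x'\le(1+O(\theta))\,\lambda\,\bigl(\ln(2Me^U)+1\bigr)\le(1+O(\theta))\,\lambda U .
\]
This proves the cost bound. It also shows that $x'_e=n^{O(1)}$, whatever the value of $T$.

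It remains to bound the number of rounds. When the discounted copy of $e$ is saturated, $x'_e+1/m$ grows by a factor of at least $1+\sigma$. This happens at most $J=O(\sigma^{-1}\log n)$ times for each arc. Set $T:=\lceil J/\theta\rceil$.

In every round $c^\pi\ge0$, and $c^\pi_e\ge p_e\ge\rho\ell_e$ unless the discounted copy of $e$ is saturated. The numbers $\ell_e$ never increase. So the average dual $\bar\pi$ of a complete phase satisfies $c^{\bar\pi}_e\ge(1-\theta)\rho\ell_e$ for every arc, with $\ell_e$ taken at the end of the phase. The weights $z_S=(1-\theta)\rho q_S$ then show that $\val(\bar\pi)\ge(1-\theta)\rho\Phi_{\rm end}$. If $\Phi_{\rm end}\ge(1-\theta)\Phi_{\rm start}$, this gives
\[
\val(\bar\pi)\ge\frac{(1-\theta)^2(1+5\theta)}{1+\theta}\,\lambda\ge(1+\theta)\lambda .
\]
Hence each complete phase either multiplies $\Phi$ by less than $1-\theta$ or multiplies $\lambda$ by at least $1+\theta$. There are $O(U/\theta)$ phases, and $\log^{O(1)}n$ rounds in total. The entries of $x'$ remain multiples of $\sigma/m$.
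\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Obtain $\cC$ from Lemma~\ref{lem:family} and $(x',\pi)$ from Lemma~\ref{lem:cover}, and let $x^+:=(4x+x')/5$. Since $x^+$ is a circulation, it suffices to check the nonempty sets $S$ that avoid $v_0$. If $S\in\cC$, both $x$ and $x'$ send at least one unit into $S$. If $S\notin\cC$, then $x^+(\delta^-(S))\ge\frac45\cdot\frac54=1$.
\end{proof}

\section{Reduction to rooted instances}\label{sec:reduce}

From now on, $x$ and $\pi$ are as in Theorem~\ref{thm:round}, and $k\ge8$. This section reduces the rounding to independent instances of the following kind. They are approximate versions of the vertebrate pairs of \cite{STV20,TV22}.

\begin{definition}\label{def:rooted}
A \emph{rooted instance} consists of the following data:
\begin{enumerate}
\item a digraph $H=(N,A)$ with $|N|\le n$, a feasible circulation $x$ in $H$, and a nonempty set $R\subseteq N$ of \emph{roots};
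\item a laminar family $\cV$ of proper subsets of $N$, with weights $z\ge0$, such that every $L\in\cV$ contains a root and satisfies $x(\delta^-(L))\le1+1/k$;
\item node weights $w\ge0$ such that $x(\delta^-(v))\le2$ whenever $w(v)>0$, and arc costs $r\ge0$.
\end{enumerate}
For an arc $e$ with head $v$, let $d_e:=\sum_{L\in\cV:\,e\in\delta^-(L)}z_L$ and $\gamma_e:=w(v)+d_e+r_e$. Distances in $H$ refer to $\gamma$. A \emph{solution} is a balanced multiset of links on $N$ in which every component contains a root. The \emph{budget} of the instance is
\[
\Lambda:=w(N)+z(\cV)+k\,(r\cdot x)+|N| .
\]
\end{definition}

Note that $\gamma\cdot x\le2\Lambda$. The main result of this section is the following.

\begin{lemma}\label{lem:reduce}
In $\tO(m)$ time, one can construct rooted instances of total size $\tO(m)$ and total budget $O(c\cdot x)$ with the following property. Solutions of total price $p$, with $\tO(m)$ distinct links and polynomial multiplicities, can be turned in $\tO(m)$ time into a tour of length at most $p+O(c\cdot x)$.
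\end{lemma}

Throughout this section, costs and distances in $G$ refer to $c^\pi$. This does not change the length of a closed walk. We first record the properties of Edmonds' dual solution that we need.

\begin{lemma}\label{lem:edmonds}
In $\tO(m)$ time, one can find a laminar family $\cL$ of subsets of $V\setminus\{v_0\}$, containing all singletons, and weights $z\ge0$ with the following properties.
\begin{enumerate}
\item We have $z(\cL)=\val(\pi)$, and $\sum_{L:e\in\delta^-(L)}z_L\le c^\pi_e$ for every arc $e$.
\item For $K\in\cL$ and $u,v\in K$, one minimum-cost arborescence computation in $G[K]$ gives a $u$--$v$ path in $G[K]$ whose cost is at most the total weight of the members $L\subsetneq K$ that meet the path and avoid $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Run Edmonds' algorithm \cite{Edm67,Tar77}, and let $\cL$ consist of the singletons and the contracted sets. Part~1 is its optimality certificate. Call an arc \emph{tight} if it satisfies part~1 with equality. The algorithm joins the maximal proper submembers of each contracted set by a directed cycle of tight arcs. It joins the maximal members to $v_0$ by an arborescence of tight arcs.

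Let $I\subseteq V\setminus\{v_0\}$. Expand the contractions from the top, omitting the arc chosen for a member if that member meets $I$ or has already been entered. The result is a branching of tight arcs with root set $I\cup\{v_0\}$. It enters every member disjoint from $I$ once, and it enters no other member. By part~1 it is optimal, so the minimum cost of such a branching is
\begin{equation}\label{eq:branching}
B(I)=\sum_{L\in\cL:\ L\cap I=\emptyset}z_L .
\end{equation}
The same expansion inside $K$, with $I=\{u\}$, shows that a minimum-cost arborescence of $G[K]$ rooted at $u$ has cost $\sum_{L\subsetneq K,\,u\notin L}z_L$. Every optimal arborescence therefore uses only tight arcs. It enters a member $L\subsetneq K$ of positive weight once if $u\notin L$, and never if $u\in L$. Its path to $v$ satisfies part~2.
\end{proof}

The lemma remains true if we discard the non-singleton members of weight zero, and we do so.

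Call $L\in\cL$ \emph{narrow} if $x(\delta^-(L))\le1+1/k$. Let $r_e\ge0$ be $c^\pi_e$ minus the total weight of the narrow members that $e$ enters. We have
\[
\sum_{L\in\cL}z_L\bigl(x(\delta^-(L))-1\bigr)\le c\cdot x-z(\cL)\le z(\cL)/k^2 ,
\]
so the members that are not narrow have total weight at most $z(\cL)/k$. Consequently,
\begin{equation}\label{eq:residual}
r\cdot x\le c\cdot x-\sum_{L\text{ narrow}}z_L\le\frac{z(\cL)}{k^2}+\frac{z(\cL)}k\le\frac{2\,c\cdot x}{k}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
We begin by defining \emph{pieces}. Each piece $K$ has a closed walk in $G[K]$, called its \emph{backbone}, and a vertex $h_K$ on this walk. The set $V$ is a piece, with $h_V:=v_0$ and the trivial backbone at $v_0$. The \emph{children} of a piece $K$ are the maximal narrow members $L\subsetneq K$ that are disjoint from its backbone. They are pieces as well. Let $b_K$ be the total weight of the members $L\subsetneq K$ that meet the backbone of $K$.

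For a piece $K\in\cL$, choose $h_K$ by descending repeatedly into a largest proper submember. Every member inside $K$ that avoids $h_K$ then has at most $|K|/2$ vertices. Let $\dist_K$ denote distance in $G[K]$, and let $z_K(v):=\sum_{L\subsetneq K,\,v\in L}z_L$. Choose $u_1\in K$ maximizing $\dist_K(h_K,u_1)$, and $u_2\in K$ maximizing $z_K(u_2)+\dist_K(u_2,h_K)$. The backbone consists of the three paths of Lemma~\ref{lem:edmonds} from $h_K$ to $u_1$, from $u_1$ to $u_2$, and from $u_2$ to $h_K$. It costs at most $3b_K$. The first and third paths show that
\begin{equation}\label{eq:radius}
\dist_K(h_K,v)\le b_K\quad\text{and}\quad z_K(v)+\dist_K(v,h_K)\le b_K\qquad\text{for all }v\in K .
\end{equation}
A member counted in $b_K$ lies in $K$ but in no child of $K$. Hence $\sum_Kb_K\le z(\cL)$.

Each piece $K$ with $|K|\ge2$ gives a rooted instance. Contract each child of $K$ to a node. If $K\ne V$, contract $V\setminus K$ to a node $o$. Delete loops and keep parallel arcs. The roots are the backbone vertices and $o$. The family $\cV$ consists of the narrow members $L\subsetneq K$ that meet the backbone; each of them is a union of nodes. Set $w(L):=z_L+2b_L$ for each child $L$, set $w(o):=2b_K$, and give all other nodes weight zero. Keep $r$ on the arcs inside $K$, and set it to zero on the arcs at $o$. All requirements of Definition~\ref{def:rooted} hold, since every piece other than $V$ is narrow.

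Next we transfer solutions to $G$. \emph{Represent} a child $L$ by $h_L$, the node $o$ by $h_K$, and any other node by itself. Put $\phi(L):=b_L$ for a child $L$, put $\phi(o):=b_K$, and let $\phi$ be zero elsewhere. We claim that, for an arc $e$ from node $a$ to node $a'$, the distance in $G$ between their representatives is at most
\[
\gamma_e+\phi(a)-\phi(a').
\]
Let $e=(u,v)$ in $G$, with $u$ in a child $L$ and $v$ in a child $L'$. A narrow member entered by $e$ belongs to $\cV$ or lies in $L'$. So $c^\pi_e\le r_e+d_e+z_{L'}+z_{L'}(v)$, where the first $z_{L'}$ is the weight of $L'$. By \eqref{eq:radius}, the walk from $h_L$ through $e$ to $h_{L'}$ costs at most $b_L+r_e+d_e+z_{L'}+b_{L'}$, as claimed. If an end of $e$ lies in $K$ but in no child, the corresponding terms vanish. If $e$ leaves $K$, we go from $u$ to $h_K$ in place of $e$. If $e$ enters $K$, we go from $h_K$ to $v$ in place of $e$. Either replacement costs at most $b_K$, and the claim follows in the same way.

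The terms $\phi$ cancel over a balanced multiset. So a solution maps to balanced links between representatives whose total distance is at most its price. Add the arcs of all backbones, which cost at most $3z(\cL)\le3\,c\cdot x$. By induction from the smallest pieces, every piece lies in one component: its children do, and its solution joins every representative to its backbone. In particular, all of $V$ is connected.

To extract a tour, pick a spanning tree of links and remove one copy of each. What remains is an integral flow with total supply at most $n-1$. Decompose it into paths and cycles with dynamic trees \cite{ST83}, recording only the ends of the paths. Discard the cycles, replace each path by one link, and restore the tree. We now have at most $2(n-1)$ balanced and connected links. Their Euler tour shortcuts to a tour of the claimed length.

Finally, we add up budgets and sizes. Over all instances, the terms $w(N)+z(\cV)$ total $O(z(\cL))$. An arc of $G$ carries its cost $r_e$ only in the instance of the smallest piece that contains both its ends. So the terms $k(r\cdot x)$ total at most $2\,c\cdot x$, by \eqref{eq:residual}. The terms $|N|$ total $O(n)$, and $n\le c\cdot x$. Each vertex lies in $O(\log n)$ pieces, and each piece is processed in time near-linear in the number of arcs that meet it.
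\end{proof}

\section{Solving a rooted instance}\label{sec:rooted}

Fix a rooted instance. The goal of this section is the following lemma.

\begin{lemma}\label{lem:rooted}
Let $k$ be a sufficiently large constant multiple of $\log n$. There is a randomized algorithm that runs in flow time $\tO(|A|)$ and returns a solution on an event $\cE$ of high probability. The expectation of its price, counted as zero outside $\cE$, is $O(\Lambda)$.
\end{lemma}

\subsection{Sampling}

Call an arc a \emph{port} if it enters some member of $\cV$, and let $P$ be the set of ports. Round each $x_e$, independently and without bias, to an adjacent multiple $\hat x_e$ of $1/k$. Let $\hat A$ be the support of $\hat x$, so that $\Pr[e\in\hat A]\le kx_e$. Let $\cE$ be the event that, for all $\emptyset\ne S\subsetneq N$ and for both $A'=A$ and $A'=A\setminus P$,
\begin{equation}\label{eq:sample}
\bigl|\hat x(A'\cap\delta^-(S))-x(A'\cap\delta^-(S))\bigr|\le x(\delta^-(S))/10 .
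\end{equation}
By the Chernoff bound, one such inequality fails with probability at most $2\exp(-k\,x(\delta^-(S))/300)$. There are $n^{O(t)}$ sets with $x(\delta^-(S))\le t$, so $\cE$ has high probability. We assume $\cE$ from now on.

By \eqref{eq:sample}, $3\hat x(\delta^+(S))\le4\hat x(\delta^-(S))$ for all $S$. Hoffman's theorem gives a circulation $y$ with $3\hat x\le y\le4\hat x$, which we find by one flow computation. It is feasible and supported on $\hat A$. For every $L\in\cV$ we have $\hat x(\delta^-(L))\le5/4$, and so $y(\delta^-(L))\le5$.

\subsection{Deleting heavy paths}

The \emph{weight} of a walk is the sum of the weights of its nodes, counted with multiplicity.

\begin{lemma}\label{lem:split}
Let $X$ be a digraph of size $s$ with positive node weights, and let $D>0$. In flow time $\tO(s)$, one can find node-disjoint paths, each of weight at least $D$, with the following property. After the paths are deleted, every strongly connected component $Z$ has a \emph{center} $c_Z\in Z$ such that, for all $v\in Z$, the digraph $X$ contains a walk from $c_Z$ to $v$ of weight less than $D$ and a walk from $v$ to $c_Z$ of weight less than $3D$.
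\end{lemma}

\begin{proof}
Compute a depth-first search forest of $X$. We use a standard property, which underlies the algorithm of \cite{Sha81}:
\begin{quote}
$(*)$ If a path ends at $t$ and none of its nodes finishes after $t$, then all its nodes are descendants of $t$.
\end{quote}
Indeed, if $(v,v')$ is an arc and $v'$ is a descendant of $t$, then $v$ cannot finish before $t$ is discovered.

The \emph{height} of a node is the largest weight of a downward forest path that starts at it. Join every non-leaf to a child of maximum height. This partitions the forest into paths, and the weight of each path is the height of its top node. Delete the paths of weight at least $D$. Every surviving node has height less than $D$. List the survivors as $u_1,\ldots,u_p$ in order of decreasing finishing time, and let $S_j:=\{u_1,\ldots,u_j\}$.

We now run a binary search. Every current strongly connected component $Z$ carries integers $i<j$ such that:
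\begin{itemize}
\item $Z\cap S_i=\emptyset$, and
\item every $v\in Z$ has a path of weight at most $2D$ to $S_j$ that uses only nodes of $S_p$.
\end{itemize}
Initially $(i,j)=(0,p)$. If $j-i\ge2$, let $l:=\lfloor(i+j)/2\rfloor$. For $v\in Z$, let $\tau(v)$ be the least weight of a path in $Z$ from $v$ to $Z\cap S_l$, or $\infty$ if this set is empty. Call $v$ \emph{near} if $\tau(v)\le D$ and \emph{far} if $\tau(v)>2D$. Every node of $Z\cap S_l$ is near.

Find a maximum family of node-disjoint paths in $Z$ from far nodes to near nodes, and delete them. Each has weight more than $D$. By maximality, no new component contains both a far node and a near node. A component without far nodes receives $(i,l)$. Any other component misses $S_l$ and receives $(l,j)$. After $O(\log n)$ rounds, $j=i+1$ for all components. The components handled in one round are disjoint, which gives the time bound.

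Let $Z$ be a final component, and let $c_Z$ be its node that finishes last. Then $c_Z\notin S_{j-1}$. Let $v\in Z$. By $(*)$, $v$ is a descendant of $c_Z$, so the forest path from $c_Z$ to $v$ has weight less than $D$. Follow the path from $v$ to $S_j$ until its first node $t\in S_j$. By $(*)$, $v$ is also a descendant of $t$. Since $t$ finishes no earlier than $c_Z$, it is an ancestor of $c_Z$ or equal to it. The forest path from $t$ to $c_Z$ has weight less than $D$. Together these give a walk from $v$ to $c_Z$ of weight less than $3D$.
\end{proof}

\subsection{Connecting all scales at once}

The next lemma is used twice, so we state it for a general set $R'\supseteq R$ and a general set $P'\subseteq\hat A$ of \emph{marked} arcs. An arc of $\hat A\setminus P'$ is \emph{free} if both its ends lie outside $R'$. For $v\notin R'$, define
\[
\omega(v):=1+w(v)+\sum_{e\text{ free with head }v}(d_e+r_e).
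\]
The $\gamma$-length of a walk of free arcs is at most its $\omega$-weight. A \emph{cluster} is a strongly connected component of the digraph of free arcs on $N\setminus R'$. Fix a center $c_Y$ in each cluster $Y$. Any two nodes of $Y$ are at distance at most $\omega(Y)$. We call $Y$ \emph{fed} if $y(\delta^-(Y)\setminus P')\ge1$.

\begin{lemma}\label{lem:connect}
Suppose that, for every cluster, the marked arcs with heads in it carry at most $5$ units of $y$. In flow time $\tO(|A|)$, one can find a balanced multiset of links of price $\gamma\cdot y+O(\omega(N\setminus R'))$ in which every component contains a node of $R'$ or the center of an unfed cluster.
\end{lemma}

\begin{proof}
We begin with the algorithm. For a cluster $Y$, let $D_i:=\omega(Y)/2^i$. The only \emph{group} of level $0$ in $Y$ is $Y$ itself. In round $i\ge1$, apply Lemma~\ref{lem:split} with threshold $D_i$ to the free arcs of each group of level $i-1$. The resulting components, with their centers, are the groups of level $i$. They are exactly the strongly connected components of $Y$ after all deletions of rounds $1,\ldots,i$.

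In a group $X$ of level $i$, every node is at distance at most $D_i$ from $c_X$ and at most $3D_i$ to $c_X$. Since $\omega\ge1$, all nodes are deleted within $O(\log n)$ rounds. For each path deleted from $X$, buy its arcs, a link from $c_X$ to its first node, and a link from its last node to $c_X$.

A group of level $0$ is \emph{active} if it is fed. A group of higher level is \emph{active} if a path is deleted from it. For each active group $X$, choose amounts $0\le\xi_{e,X}\le y_e$ on the arcs $e\in\delta^-(X)$ with total exactly $1$. At level $0$, use only unmarked arcs. This is possible because $y$ is feasible and active clusters are fed.

We build a network with a circulation in it. Every network node has a \emph{location} in $N$, and the nodes of $N$ are their own locations. Each active group $X$ has a \emph{hub}, which is an arc with flow $1$ whose two ends are located at $c_X$. Let $e=(u,v)\in\hat A$, and let $X_1,\ldots,X_q$ be the active groups with $\xi_{e,X}>0$, in order of increasing level. All of them contain $v$. Replace $e$ by a path
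\[
u\to e_0\to e_1\to\cdots\to e_q\to v
\]
with flow $y_e$, where all nodes $e_j$ are located at $v$. For each $j$, divert $\xi_{e,X_j}$ units from the arc $e_{j-1}\to e_j$, sending them from $e_{j-1}$ through the hub of $X_j$ to $e_j$.

The arc $u\to e_0$ costs $\gamma_e$. If $e$ is marked and $v$ lies in a cluster $Y$, this arc costs an additional $2\omega(Y)$. Arcs into and out of a hub of level $i$ cost $3D_i$ and $D_i$, respectively. All other arcs cost nothing.

Round this circulation. For every unit of flow on a network arc, buy the link between the locations of its ends. For every unit on a marked arc with head $v$ in a cluster $Y$, also buy the links from $v$ to $c_Y$ and back. The purchased links are balanced.

Next we bound the price. A path deleted from a group of level $i$ has weight at least $D_i/2$, so its links cost at most $9$ times its weight. A hub of level $i\ge1$ adds $4D_i$ to the cost of the circulation, which is at most $8$ times the weight of a path deleted from its group. A hub of level $0$ adds $4\omega(Y)$. The marked arcs into $Y$ add at most $10\omega(Y)$. The deleted paths are disjoint, so the total price is $\gamma\cdot y+O(\omega(N\setminus R'))$.

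It remains to prove connectivity. Call a node \emph{attached} if its component contains a node of $R'$ or the center of an unfed cluster. We treat the clusters in topological order with respect to the free arcs, and the levels of each cluster in increasing order. Let $Y$ be a cluster, and suppose that all nodes of earlier clusters are attached. Then the tail of every unmarked arc of $\hat A$ that enters $Y$ is attached, since it lies in $R'$ or in an earlier cluster.

We first show that $c_Y$ is attached. This holds by definition if $Y$ is unfed. Otherwise, the rounded circulation contains a cycle through the hub of $Y$. This hub comes first on every subdivided arc that feeds it. So the cycle passes through the tail of an unmarked arc entering $Y$, and $c_Y$ is attached. The paths deleted in round $1$ are therefore attached too.

Now let $X\subseteq Y$ be active of level $i\ge1$. Suppose that the centers of the active groups of lower level in $Y$ are attached, and hence that all nodes deleted in rounds $1,\ldots,i$ are attached. Let $\Gamma$ be a cycle of the rounded circulation through the hub of $X$. Its locations all lie in one component. We are done in each of the following cases:
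\begin{enumerate}
\item $\Gamma$ uses a hub of lower level in $Y$;
\item $\Gamma$ uses a marked arc with head in $Y$, because its component then contains $c_Y$;
\item $\Gamma$ uses an unmarked arc that enters $Y$.
\end{enumerate}
Suppose that none of them occurs. Then all locations of $\Gamma$ lie in $Y$. Each change of location is either a free arc or a jump within a group of level at least $i$. Tracing $\Gamma$ backwards from the hub of $X$, we meet no hub of lower level, so we reach the tail $u\notin X$ of an arc that enters $X$.

Replace every jump by a path of free arcs inside its group. These paths avoid the nodes deleted in rounds $1,\ldots,i$. If the locations of $\Gamma$ avoided those nodes too, we would have a closed walk through $c_X$ and $u$ in what is left of $Y$ after round $i$. This is impossible, because $X$ is a strongly connected component there. So $\Gamma$ visits an attached node. Hence $c_X$ and the paths deleted from $X$ are attached. Every node of $Y$ is eventually deleted, which completes the induction.

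There are $O(\log n)$ rounds, and the network has size $O(|A|\log n)$. The time bound follows.
\end{proof}

\subsection{Reaching the unfed clusters}

In this subsection, $R'=R$ and $P'=P\cap\hat A$. No free arc enters a member of $\cV$. So each cluster is either contained in or disjoint from each member. If some port has its head in a cluster $Y$, let $L_Y$ be the smallest member containing $Y$. Every port with head in $Y$ enters $L_Y$. In particular, the hypothesis of Lemma~\ref{lem:connect} holds.

If $Y$ is unfed, then $\hat x(\delta^-(Y)\setminus P)<1/3$. By \eqref{eq:sample},
\begin{equation}\label{eq:portmass}
x(P\cap\delta^-(Y))\ge\tfrac9{10}\,x(\delta^-(Y))-\tfrac13\ge\tfrac12 .
\end{equation}

\begin{lemma}\label{lem:reach}
Let $Y_1,\ldots,Y_p$ be distinct unfed clusters with penalties $\mu_1,\ldots,\mu_p\ge0$ of total $\mu$. In flow time $\tO(|A|)$, one can find a balanced multiset of links with the following property. Its price, plus the penalties of the clusters whose centers it does not connect to a root, is at most
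\[
4\,\gamma\cdot x+2\omega(N\setminus R)+4\mu/k .
\]
\end{lemma}

\begin{proof}
Write $L_j:=L_{Y_j}$. We work with all of $A$ and with the unsampled circulation $x$. Subdivide every arc $e=(u,v)$ by a midpoint, located at $u$, and put the midpoint into exactly those members of $\cV$ that contain both $u$ and $v$. The first half of $e$ costs nothing, and the second half costs $\gamma_e$. Now only first halves leave members, and only second halves enter them. No arc joins two disjoint members. Any set that contains an original node and misses another is still entered by at least one unit of $x$.

We first find a flow that heads inward. By one flow computation, find $f$ maximizing
\[
\sum_j\mu_j\bigl(f(\delta^-(L_j))-f(\delta^+(L_j))\bigr)
\]
subject to $0\le f\le x$ and $f(\delta^+(v))\ge f(\delta^-(v))$ for all $v\notin R$. We claim that the maximum is at least $\mu$.

Let $h(v):=\sum_{j:v\in L_j}\mu_j$. The objective equals $\sum_vh(v)\bigl(f(\delta^-(v))-f(\delta^+(v))\bigr)$. By linear programming duality, its maximum equals the minimum of
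\[
\sum_{e=(u,v)}x_e\max\{g(v)-g(u),0\}=\int_{-\infty}^{\infty}x\bigl(\delta^-(\{g>t\})\bigr)\,dt
\]
over all functions $g\le h$ that agree with $h$ on $R$.

Fix such a function $g$ and a number $t\ge0$. Let $\cM_t$ consist of the maximal members $L$ with $\sum_{j:L_j\supseteq L}\mu_j>t$. These sets partition $\{h>t\}$, which contains $\{g>t\}$. For $L\in\cM_t$, the set $L\cap\{g>t\}$ contains the roots of $L$, so at least one unit of $x$ enters it. No arc joins two sets of $\cM_t$. Hence $x(\delta^-(\{g>t\}))\ge|\cM_t|$. A member $L$ belongs to $\cM_t$ for an interval of values $t$ of length $\sum_{j:L_j=L}\mu_j$. So the integral is at least $\mu$, which proves the claim.

Since $x(\delta^-(L_j))\le1+1/k$, the claim bounds the loss by the excess:
\begin{equation}\label{eq:loss}
\sum_j\mu_j\bigl((x-f)(\delta^-(L_j))+f(\delta^+(L_j))\bigr)\le\mu/k .
\end{equation}

Next, take two copies of the subdivided digraph. Layer $1$ carries $4f$, and layer $0$ carries $4(x-f)$. Add arcs of cost zero from layer $0$ to layer $1$ at every node, and from layer $1$ to layer $0$ at the roots only. By the constraints on $f$, these arcs complete the two flows to a circulation.

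Call $j$ \emph{good} if $(x-f)(\delta^-(L_j))\le1/4$. For good $j$, by \eqref{eq:portmass}, the second halves of the ports entering $Y_j$ carry at least one unit in layer $1$. Divert exactly one unit of this flow through a hub located at $c_{Y_j}$ and back to the original heads, at an extra cost of $2\omega(Y_j)$. In addition, for every $j$, charge $\mu_j$ for each unit that leaves $L_j$ in layer $1$. Round this circulation, and buy the links between locations as before.

Let $j$ be good, and consider a cycle of the rounded circulation through its hub. If the cycle visits no root, it stays in layer $1$. It enters $L_j$ on its way to the hub, so it also leaves $L_j$. A diversion never leaves a member of $\cV$, so the cycle leaves $L_j$ on an arc that is charged $\mu_j$. Thus the charges cover the penalties of all good indices that fail.

If $j$ is not good, then $\mu_j\le4\mu_j(x-f)(\delta^-(L_j))$. Before rounding, the charges total $4\sum_j\mu_jf(\delta^+(L_j))$, and the other costs total at most $4\gamma\cdot x+2\omega(N\setminus R)$. The bound now follows from \eqref{eq:loss}.
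\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rooted}]
After sampling and computing $y$, the algorithm takes three steps.
\begin{enumerate}
\item Apply Lemma~\ref{lem:connect} with $R'=R$ and $P'=P\cap\hat A$.
\item Let $Q_1,\ldots,Q_p$ be the resulting components that contain no root. In each $Q_j$, choose the center of an unfed cluster $Y_j$. Let $\mu_j$ be the sum of $d_e$ over the arcs $e\in\hat A$ with head in $Q_j$. Apply Lemma~\ref{lem:reach}.
\item Let $R'$ be the set of nodes that are now connected to a root. Apply Lemma~\ref{lem:connect} with this $R'$ and with $P'=\emptyset$.
\end{enumerate}
In Step~3 every cluster is fed, because $y$ is feasible. So the union of the three purchases is a solution.

To bound the price, let $\Omega:=|N|+w(N)+r(\hat A)$. In Steps~1 and~2, all free arcs have $d_e=0$, so $\omega(N\setminus R)\le\Omega$. Step~1 therefore costs $\gamma\cdot y+O(\Omega)$. Every arc of $\hat A$ has $\hat x_e\ge1/k$, so
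\[
\mu\le d(\hat A)\le k\sum_{L\in\cV}z_L\,\hat x(\delta^-(L))\le\tfrac54\,k\,z(\cV).
\]
Let $\mu^*$ be the total penalty of the centers that Step~2 fails to connect. By Lemma~\ref{lem:reach}, the price of Step~2 plus $\mu^*$ is at most $4\gamma\cdot x+2\Omega+5z(\cV)$. In Step~3, every free arc has its head in a component $Q_j$ whose center was not connected. Hence $\omega(N\setminus R')\le\Omega+\mu^*$, and Step~3 costs $\gamma\cdot y+O(\Omega+\mu^*)$.

On $\cE$, the total price is thus $O(\gamma\cdot\hat x+\gamma\cdot x+\Omega+z(\cV))$. We have $\mathbb E[\gamma\cdot\hat x]=\gamma\cdot x\le2\Lambda$ and $\mathbb E[r(\hat A)]\le k(r\cdot x)$. The expectation is therefore $O(\Lambda)$. Each step runs in flow time $\tO(|A|)$.
\end{proof}

\section{Fast asymmetric TSP}\label{sec:final}

We now assemble the results, first sequentially and then in parallel.

\subsection{Algorithm, correctness, and runtime}

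\begin{proof}[Proof of Theorem~\ref{thm:round}]
Construct the instances of Lemma~\ref{lem:reduce}, and solve each of them by Lemma~\ref{lem:rooted}. There are $O(n)$ instances, so all the events $\cE$ hold together with high probability. By Markov's inequality, with probability at least $1/2$ we obtain solutions of total price $O(c\cdot x)$.

Repeat this $O(\log n)$ times, abandoning a repetition if one of its steps cannot be carried out. Among the repetitions that solve every instance, keep one of least total price, and turn it into a tour by Lemma~\ref{lem:reduce}. The instances have total size $\tO(m)$, so the flow time is $\tO(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Apply Theorem~\ref{thm:lp} with $\varepsilon=k^{-2}$, and then Theorem~\ref{thm:round}. Since $c\cdot x\le2\val(\pi)\le2\LP$, the tour has length $O(\LP)$. With the flow algorithm of \cite{BCK23}, the running time is $m^{1+o(1)}$.
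\end{proof}

\subsection{Parallel implementation}

We use the following known results. Minimum-cost flow with polynomially bounded integer data is in RNC, by reduction to minimum-weight perfect matching \cite{KUW86,MVV87}. Depth-first search in digraphs is in RNC \cite{AAK90}. Listing all cuts within a constant factor of the minimum is in RNC \cite{KS96}. Minimum-cost arborescences \cite{Lov85} and Euler tours \cite{AV84} can be computed in NC. So can shortest paths, strongly connected components, and heights in a forest, by repeated matrix squaring.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
We go through the sections in order.

In Section~\ref{sec:lp}, we replace Lemma~\ref{lem:family} by an explicit list. It consists of the sets $S\subseteq V\setminus\{v_0\}$ with $x(\delta^-(S))<5/4$, together with the singletons in $V\setminus\{v_0\}$. The quantities \eqref{eq:weights} are then evaluated directly. The rest of the section consists of polylogarithmically many flow, shortest-path, and arborescence computations.

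In Section~\ref{sec:reduce}, we must recover Edmonds' dual without running his algorithm. By \eqref{eq:branching}, for all $u,v\in V\setminus\{v_0\}$, not necessarily distinct,
\[
Z(u,v):=\sum_{L\ni u,v}z_L=B(\emptyset)-B(\{u\})-B(\{v\})+B(\{u,v\}).
\]
Each term on the right is one minimum-cost arborescence computation, and all of them can be done at once. The members of positive weight that contain $u$ are the sets $\{v:Z(u,v)\ge t\}$, where $t$ ranges over the positive values of $Z(u,\cdot)$. Their weights are the gaps between consecutive values, starting from zero. This determines $\cL$ and $z$.

The pieces form a tree of depth $O(\log n)$. Each backbone needs shortest paths and three arborescences. The final links have polynomial multiplicities, so we can write down all copies, compute an Euler tour, and keep the first visit to each vertex.

In Section~\ref{sec:rooted}, the instances are independent, as are the repetitions. Lemma~\ref{lem:split} uses one depth-first search followed by $O(\log n)$ rounds of shortest paths, maximum flow, and strongly connected components. Lemma~\ref{lem:connect} uses $O(\log n)$ rounds of Lemma~\ref{lem:split}, on disjoint groups, followed by one flow computation. The amounts $\xi_{e,X}$ are obtained from prefix sums. Lemma~\ref{lem:reach} uses two flow computations.

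The whole algorithm thus has polylogarithmically many stages, each of which is in RNC.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
Let $b$ be the least number such that the arcs of cost at most $b$ form a strongly connected spanning subgraph. It is found by binary search over the arc costs. If $b=0$, every tour has length zero. Otherwise, $b\le\OPT\le n^2b$.

Delete all arcs of cost more than $n^2b$, and replace each remaining cost $c_e$ by $\lfloor c_en^2/b\rfloor+1$. An optimal tour is realized by a closed walk with at most $n^2$ arcs. So the new optimum is at most $(n^2/b)(\OPT+b)\le(2n^2/b)\OPT$. The original length of any tour is at most $b/n^2$ times its new length. Now apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
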